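\documentclass[a4paper,english,fontsize=10pt,parskip=half,abstracton]{scrartcl}
\usepackage{babel}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[a4paper,left=20mm,right=20mm,top=30mm,bottom=30mm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\operatorname{C}}
\newcommand{\N}{\operatorname{N}}
\newcommand{\Z}{\operatorname{Z}}
\newcommand{\cohom}{\operatorname{H}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\sEnd}{\underline{\operatorname{End}}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\tr}{\operatorname{tr}}
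\newcommand{\cone}{\operatorname{cone}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}

\title{Rouquier's Conjecture\\ for cyclic hyperfocal subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\frenchspacing
\maketitle
\begin{abstract}\noindent
We show that every $p$-block of a finite group with a nontrivial cyclic hyperfocal subgroup is splendidly Rickard equivalent to its Brauer correspondent. This proves Rouquier's Conjecture for cyclic hyperfocal subgroups, with no restriction on the defect group. In particular, for odd $p$ every block with a nonabelian metacyclic defect group $D$ and inertial quotient $E$ is splendidly Rickard equivalent to the group algebra of $D\rtimes E$. The classification of the finite simple groups is not used.
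\end{abstract}

\textbf{Keywords:} Rouquier's Conjecture, hyperfocal subgroup, metacyclic defect groups, splendid equivalence\\
\textbf{AMS classification:} 20C20, 16E35

\section{Introduction}
Many equalities between the invariants of a block and those of a local block are expected to come from equivalences of derived categories. Let $\cO$ be a complete discrete valuation ring of characteristic $0$ with algebraically closed residue field $k$ of characteristic $p$. Let $B$ be a block of $\cO G$ with defect group $D$, inertial quotient $E$ and hyperfocal subgroup $Q\le D$. Rouquier's Conjecture \cite[A.2]{Rouquier} predicts a basic Rickard equivalence between $B$ and its Brauer correspondent in $\N_G(Q)$ whenever $Q$ is abelian. It extends Brou\'e's Conjecture to certain nonabelian defect groups.

If $p$ is odd and $D$ is nonabelian metacyclic, then $Q$ is cyclic. Sambale \cite{Sambale} proved Brauer's Height Zero Conjecture for these blocks, and he obtained the numbers $k_i(B)$ of characters of height $i$ in special cases (see also \cite{Sambale2}). The Height Zero Conjecture has since been proved in general \cite{MNST}. For blocks with cyclic $Q$, Watanabe \cite{Watanabe} determined the numbers $k(B)$ and $l(B)$ of irreducible ordinary and Brauer characters. Hu and Zhou constructed an isotypy with the Brauer correspondent when $D/Q$ is abelian. This includes the metacyclic case, which was also studied by Tasaka and Watanabe. Hu, Zhang and Zhou obtained a derived equivalence when $D$ is abelian. We refer to the introduction of \cite{HZZ} for the results of Hu, Zhang and Zhou. In \cite{HZZ} they show for arbitrary $D$ that the hyperfocal \emph{subalgebra} of $B$ is Rickard equivalent to $\cO[Q\rtimes E]$. Derived equivalences for certain principal blocks with nonabelian metacyclic defect groups were investigated by Okuyama \cite{Okuyama}.

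We prove that $B$ itself is splendidly Rickard equivalent to $\cO[D\rtimes E]$ whenever $Q\ne1$ is cyclic (Theorem~\ref{main}). Since the case $Q=1$ is Puig's theorem on nilpotent blocks \cite{PuigNil}, this settles Rouquier's Conjecture for all cyclic hyperfocal subgroups. As far as we know, even the existence of a derived equivalence was open for the extraspecial defect group of order $p^3$ and exponent $p^2$. The isotypy appears to be new when $D/Q$ is nonabelian. We do not treat noncyclic abelian hyperfocal subgroups.

The source algebra of $B$ is graded by the $p$-group $D/Q$, and the difficulty is that a derived equivalence of identity components need not extend to the whole algebra. In the first part of the paper we show that, with one exception, graded \emph{stable} equivalences nevertheless lift to derived equivalences (Theorem~\ref{lift}). The main case is that of a grading group of order $p$. There the obstruction to extending is a vector over $\FF_p$, and it can be removed by an affine Weyl group. In the second part we glue local equivalences along all subgroups of $D$. This follows the strategy which Rouquier \cite{Rouquier} carried out for abelian defect groups of small rank.

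\section{Graded equivalences}
Until the proof of Theorem~\ref{main} we work over $k$, and $p$ is odd. Modules are finitely generated and complexes are bounded, unless they are resolutions or periodic. We identify the stable category of a self-injective algebra with the derived category modulo perfect complexes, and we write $\sim$ for isomorphism in it.

Let $Q=\langle x\rangle$ be a cyclic $p$-group of order $q>1$, and let $Q_0$ be its subgroup of order $p$. Let $E\le\Aut(Q)$ have order $e>1$ dividing $p-1$. Put $H:=Q\rtimes E$ and $\Gamma:=kH$. Choose an $E$-eigenvector $w\in kQ$ congruent to $x-1$ modulo $(x-1)^2$. Then $w^{q-1}$ is the sum $\widehat Q$ of the elements of $Q$, and $\cZ:=(kQ)^E$ is generated by $v:=w^e$. We label the simple $\Gamma$-modules $S_\lambda$ and their projective covers $P_\lambda$ by $\lambda\in\ZZ/e\ZZ$, where $S_\lambda$ affords the character of $E$ on $kw^\lambda$. Then $\End_H(P_\lambda)=\cZ$. We set
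\[\alpha_\lambda:=\cone(w\colon P_{\lambda+1}\to P_\lambda).\]
The center of $\Gamma$ is spanned by $\cZ$ and the elements $z_\lambda$ which act on $P_\mu$ as $\delta_{\lambda\mu}\widehat Q$. For an endomorphism $h$ of a complex of projective $\Gamma$-modules, let $\tr(h)$ be the alternating sum of the coefficients of $w^{q-1}$ in the diagonal entries of $h$. This is the trace attached to a symmetrizing form. Hence it is homotopy invariant and gives a perfect pairing between $\Hom(U,V)$ and $\Hom(V,U)$. Note that $\tr(\mathrm{id})=0$.

Let $N$ be a $p$-group acting on $Q$, and put $L:=Q\rtimes(E\times N)$ and $D:=Q\rtimes N$. The $S_\lambda$ and $\Gamma=\bigoplus P_\lambda$ are $kL$-modules, with $N$ acting trivially and by conjugation respectively.

By a \emph{crossed product} we mean a crossed product $A=\bigoplus_{n\in N}A_n$ whose identity component $\Lambda=A_1$ is symmetric and indecomposable. Graded $(A,A')$-bimodules $M$ correspond via $M\mapsto M_1$ to modules over the diagonal algebra $\bigoplus_n A_n\otimes (A'_{n^{-1}})^{\mathrm{op}}$. Their stable and derived categories are those of this algebra. Let $M$ be a complex of graded bimodules which are projective on both sides. We call $M$ a \emph{graded stable} (or \emph{derived}) \emph{equivalence} from $A'$ to $A$ if it has a tensor inverse in the stable (or derived) category. It is a graded derived equivalence if and only if $M_1$ is a two-sided tilting complex. We say that $M$ \emph{lifts} if it is stably isomorphic to a graded derived equivalence. We write $MX:=M\otimes_{A'}X=M_1\otimes_{A'_1}X$, and $M|_{N'}$ for the part of $M$ graded by $N'\le N$.

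If a complex $X$ of $A$-modules is perfect over $\Lambda$, then the derived Hom complex $\Hom_\Lambda(X,Y)$ is a complex of $kN$-modules. Its Tate cohomology consists of the stable maps $X\to Y[i]$. A $kN$-module without Tate cohomology is free. So for a graded stable equivalence $M$ from $kL$ to $A$ and an $H$-perfect $X$ we have
\begin{equation}\label{enriched}
\Hom_\Lambda(MX,MY)\sim\Hom_H(X,Y)\quad\text{over }kN.
\end{equation}

We use the following known results.
\begin{enumerate}[(R1)]
\item An indecomposable symmetric algebra $\Lambda$ which is stably equivalent to $\Gamma$ is a Brauer tree algebra with $e$ edges, and every stable equivalence of Morita type between them lifts. A stable autoequivalence of $\Gamma$ maps simple modules to syzygies of simple modules \cite{GR,Rickard89,Linckelmann96}. All basic tilting complexes of $\Lambda$ are connected by mutations \cite{Aihara}. A perfect complex $T$ with $e$ nonisomorphic indecomposable summands and $\Hom(T,T[i])=0$ for $i\ne0$ is tilting \cite{AH}.
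\item Every $N$-invariant tilting complex of $\Lambda$ is the one-sided complex underlying $\Phi_1$ for a graded derived equivalence $\Phi$ from some crossed product to $A$ \cite{Marcus}.
\item A stable equivalence of Morita type between indecomposable nonsimple self-injective algebras which maps simple modules to simple modules is stably isomorphic to a Morita equivalence \cite{Linckelmann96}. The graded version follows, since by Green's theorem indecomposable graded bimodules stay indecomposable when the grading is forgotten.
\item A perfect complex $U$ over $\Gamma$ is \emph{spherical} if $\End(U)\cong k[\epsilon]/(\epsilon^2)$ and $\Hom(U,U[i])=0$ for $i\ne0$. Then $\sigma_U:=\cone(U\otimes U^*\to\Gamma)$ is a two-sided tilting complex \cite{RZ,ST}. The $\alpha_\lambda$ are spherical, and so are the $P_\lambda$ if $q=e+1$. The derived Picard group of $\Gamma$ is generated by the shift, the Picard group and the twists along these objects \cite{Zvonareva}. If $q=e+1$, the $\sigma_{\alpha_\lambda}$ can be omitted, because $\alpha_\lambda=\sigma_{P_{\lambda+1}}P_\lambda$.
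\item Let $P$ be a $p$-group whose poset $\mathcal A_{\ge2}(P)$ of noncyclic elementary abelian subgroups is nonempty and connected. Then the group $T(P)$ of endotrivial modules is infinite cyclic, generated by $\Omega k$ \cite{Alperin,CT}.
\end{enumerate}
If $N\ne1$, then $\mathcal A_{\ge2}(D)$ is contractible, so (R5) applies to $D$. Indeed, either $\C_N(Q)\ne1$ and $\Z(D)$ is noncyclic, or $D$ is metacyclic and the poset is a point. Note also that $\sigma_U$ is a graded derived autoequivalence of $kL$ whenever $U$ is a complex of $kL$-modules which is spherical over $H$.

\begin{Lemma}\label{reduce}
Let $M$ be a graded stable equivalence from $kL$ to $A$ such that $M|_{N'}$ lifts. Then after composing $M$ with a graded derived equivalence, $\Lambda\cong\Gamma$ and $M|_{N'}$ is stably a Morita equivalence.
\end{Lemma}
\begin{proof}
Since $e<p$, the group $N$ fixes each projective $\Lambda$-module up to isomorphism. Hence it fixes all iterated mutations of $\Lambda$, and so all tilting complexes by (R1). Apply (R2) to the one-sided complex of a lift of $M|_{N'}$, and replace $M$ by $\Phi^{-1}M$.
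\end{proof}

\begin{Lemma}\label{top}
Let $X$ be a $kL$-module which is projective over $H$. If $\Hom_H(X,S_\lambda)\sim k$ and $\Hom_H(X,S_\mu)\sim0$ for $\mu\ne\lambda$, then $X$ is stably isomorphic to an extension of $P_\lambda|_H$ to $L$.
\end{Lemma}
\begin{proof}
A free summand of $\Hom_H(X,S_\mu)$ gives an epimorphism $X\to S_\mu\otimes kN$. The projective cover $P_\mu\otimes kN$ of the target then maps to $X$. This map is split injective over $H$, and therefore over $L$. So if $X$ has no projective summands, the head of $X|_H$ is $S_\lambda$.
\end{proof}

\section{The groups $C_{p^m}\times C_p$ and $M_{p^{m+1}}$}
In this section $N=C=\langle y\rangle$ has order $p$. Either $C$ acts trivially on $Q$, or we may assume $y(x)=x^{1+q/p}$. We call the latter the \emph{faithful case}. We write $Q_C$, $H_C$, $D_C$ and $L_C=H_C\times C$ for the centralizers of $C$, and $\Gamma_C:=kH_C$. The objects $P^C_\lambda$ and $\alpha^C_\lambda$ are defined for $\Gamma_C$ as above. The symbol $\Ind$ means induction from $L_C$ to $L$, so that $P_\lambda=\Ind P_\lambda^C$.

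Projective $kL$-modules have class $0$ in $K_0(\operatorname{proj}\Gamma)/p$. Applying an inverse of $M$ therefore shows:
\begin{equation}\label{basis}
\text{for a graded stable equivalence $M$ from $kL$ to $A$, the $MP_\lambda$ form a basis of }K_0(\operatorname{proj}\Lambda)/p.
\end{equation}

\subsection{Crossed products}
For $f\in kQ$ let $\nu(f):=\prod_{i=0}^{p-1}y^i(f)$ be the norm.

\begin{Lemma}\label{norm}
Suppose that $1+a\widehat Q=\nu(f)$ with $a\in k$. Then $a\in\FF_p$, and $a=0$ if $C$ acts trivially.
\end{Lemma}
\begin{proof}
For the trivial action we have $\nu(f)\in k[w^p]$, and $a=0$ follows. Consider the faithful case. The map $f\mapsto\Br_C(\nu(f))$ is a ring homomorphism which agrees with $f\mapsto f^p$ on $k$ and on $x$. Hence $f^p=1+a\widehat{Q_C}$. This means that the image of $f$ in $k[Q/Q_0]$ is $1+a^{1/p}\widehat{Q/Q_0}$.

The derivation $\partial\colon x^i\mapsto ix^i$ commutes with $y$ and passes to $k[Q/Q_0]$. Put $g:=f^{-1}\partial f$. Taking logarithmic derivatives gives $\sum_jy^j(g)=a\sum_iix^i$. The coefficient of $x$ on the left is the coefficient of $xQ_0$ in the image of $g$, and this is $a^{1/p}$. Thus $a^{1/p}=a$.
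\end{proof}

For a $C$-invariant unit $c\in\Z(\Gamma)$ let $A_c$ be the crossed product generated by $\Gamma$ and a unit $u$ which acts on $\Gamma$ as $y$ and satisfies $u^p=c$. Let $U$ be a $y$-invariant perfect $\Gamma$-complex with $\End(U)\cong k[\epsilon]/(\epsilon^2)$. Choose a $y$-semilinear automorphism $u_U$ of $U$, scaled so that $\gamma_U:=u_U^pc^{-1}$ is unipotent, and set
\[o(U):=\tr(\gamma_U).\]
Conjugation by $u_U$ is trivial on $\End(U)$, and $(1+k\epsilon)^p=1$. So $o(U)$ does not depend on $u_U$. We can view $u_U$ as an isomorphism $\Gamma u\otimes_\Gamma U\to U$ and $\gamma_U$ as its $p$-th iterate. Hence $\gamma_U$ does not depend on the choice of $u$, and it is preserved by graded derived equivalences. If $U$ extends to $A_c$, then $o(U)=0$.

In the faithful case we compute $o$ as follows. Regard $kQ$ as a quotient of the completed group algebra $k[[w]]$ of $\ZZ_p$. Here $E$ acts through roots of unity in $\ZZ_p$, with $w$ an eigenvector, and $y$ acts through $1+q/p$. Since $(1+q/p)^p\equiv1+q\pmod{pq}$, we have $y^p(w)\equiv w+w^q\pmod{w^{q+1}}$. The $\Gamma$-module $I_a:=w^ak[[w]]/w^{a+q}k[[w]]$ is isomorphic to $P_a$, and $y$ acts semilinearly on it. Moreover,
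\begin{equation}\label{mono}
y^p\text{ acts on $I_a$ as multiplication by }1+aw^{q-1}.
\end{equation}
The natural maps $I_b\to I_a$ for $b\ge a$ commute with $y$.

\begin{Proposition}\label{crossed}
Let $|N|=p$. If there is a graded stable equivalence $M$ from $kL$ to $A$, then there is also a graded derived equivalence.
\end{Proposition}
\begin{proof}
By (R1) and Lemma~\ref{reduce} we may assume that $\Lambda=\Gamma$, that $M$ is a bimodule, and that $M_1\sim\Gamma$ as $(\Gamma,\Gamma)$-bimodules. Let $u\in A_y$ be a unit. Then $M_1$, and hence $\Gamma$, is invariant under twisting by $(u,y)$. So $u$ acts as $y$ up to an inner automorphism, and $A=A_c$ for some $c$.

Let $c_\mu\in\cZ^\times$ be the action of $c$ on $P_\mu$, and write $MP_\lambda|_\Gamma=\bigoplus P_\mu^{n_{\lambda\mu}}$. The element $u$ acts semilinearly on the top exterior power of this free $kQ$-module. Therefore the determinant $\prod_\mu c_\mu^{n_{\lambda\mu}}$ of $c$ is a norm. The group of invariant units modulo norms is annihilated by $p$. So by \eqref{basis} every $c_\mu$ is a norm from $kQ$, and even from $\cZ$ because $p\nmid e$. After multiplying $u$ by a unit of $\cZ$ we have $c_0=1$, and then $c=1+\sum a_\lambda z_\lambda$ with $a_0=0$. Lemma~\ref{norm} shows that $c=1$ if $C$ acts trivially. In the faithful case it shows that all $a_\lambda$ lie in $\FF_p$.

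In the faithful case \eqref{mono} gives
\[b_\lambda:=-o(\alpha_\lambda)=1+a_\lambda-a_{\lambda+1}.\]
Thus $b$ lies in the affine space $\mathcal B:=\{b\in\FF_p^e:\sum b_\lambda=e\}$, and $A=kL$ if $b=(1,\ldots,1)$.

Let $\alpha=\alpha_\mu$. The bimodule complex $\sigma_\alpha$ is invariant under $(y,y)$. By (R2) it is therefore the identity component of a graded derived equivalence from some $A_{c'}$ to $A_c$. The previous two paragraphs apply to $A_{c'}$ as well. We have $\sigma_\alpha U=\cone(\alpha\otimes\Hom_H(\alpha,U)\to U)$. Since $\tr(\mathrm{id}_\alpha)=0$, the functor $\sigma_\alpha$ preserves $\tr$. The maps $u_\alpha$ and $u_U$ induce a semilinear automorphism of the cone. The corresponding $\gamma$ is $\gamma_U$ on $U$. On the other part it is the tensor product of $\gamma_\alpha$ with a map that is unipotent on cohomology. Hence, with $\chi$ the Euler form,
\[o(\sigma_\alpha U)=o(U)-\chi(\alpha,U)o(\alpha),\qquad\text{and so}\qquad b'_\lambda=b_\lambda-\chi(\alpha_\mu,\alpha_\lambda)b_\mu.\]
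The matrix $(\chi(\alpha_\mu,\alpha_\lambda))$ is the affine Cartan matrix of type $\widetilde A_{e-1}$. So these maps give the action of the affine Weyl group on weights of level $e$, reduced modulo $p$. This group contains the translations by $e$ times the rows of the Cartan matrix. The finite Cartan matrix has determinant $e\not\equiv0\pmod p$, so these translations are transitive on $\mathcal B$. Thus we can reach $b=(1,\ldots,1)$.
\end{proof}

\subsection{Passing to the centralizer}
We denote by $V_C$ the line determined by $C$ in the cohomology variety of a group containing $C$. The next lemma is a special case of results of Benson \cite{Benson}.

\begin{Lemma}\label{green}
Let $X$ be an indecomposable nonprojective $kL$-module which is projective over $H$. Then its variety is a line. If this line is not $V_C$, then $X$ is stably induced from $D_C$. Moreover, $\Ind$ is an equivalence between the stable categories of modules with variety in $V_C$. For such $kL_C$-modules we have $\Hom_H(\Ind U,\Ind U')\sim\Hom_{H_C}(U,U')$.
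\end{Lemma}
\begin{proof}
The only maximal elementary abelian subgroup of $D$ is $Q_0\times C$, and its centralizer $D_C$ is normal in $L$. So the variety of $D_C$ is a plane. Its lines other than that of $Q_0$ form an affine line, on which $L/D_C$ acts faithfully as $E$ or as $\FF_p\rtimes E$. The stabilizer of $V_C$ is $L_C$, and such a line which is not conjugate to $V_C$ has stabilizer $D_C$. By the Mackey formula, induction from the stabilizer of a line $\ell$ is stably fully faithful on modules with variety $\ell$.

By Carlson's connectedness theorem $X|_{D_C}$ is stably a sum of modules supported on single lines, and $D/D_C$ permutes these lines freely. Hence some relative trace from $D_C$ to $D$ restricts stably to the identity of $X|_{D_C}$. By Chouinard's theorem this trace is a stable automorphism of $X|_D$. So $X$ is relatively $D_C$-projective. It is then a summand of a module induced from the stabilizer of a line $\ell$, where the inducing module has variety $\ell$. By full faithfulness $X$ is itself stably of this form. The last claim follows like \eqref{enriched}.
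\end{proof}

We say that $X$ has \emph{type} $T$ if $X\sim\Ind U$ for a complex $U$ of $kL_C$-modules with variety in $V_C$ such that $U|_{H_C}\cong T$ in the derived category. The next proof uses two ideas from the theory of hypersurfaces: a Koszul construction (compare \cite{Dyckerhoff}) and the gradability of rigid objects (compare \cite{KMV}).

\begin{Proposition}\label{type}
Let $F$ be a graded stable autoequivalence of $kL$. Then there are a tilting complex $T$ of $\Gamma_C$ with $\End(T)^{\mathrm{op}}\cong\Gamma_C$ and an element $z\in\Z(\Gamma_C)$ with $z^p=1$ such that $F\Gamma\sim\Ind T$, where $y$ acts on $T$ as $z$. In particular $F\Gamma$ has type $T$.
\end{Proposition}
\begin{proof}
Put $X:=F\Gamma$. Then $\sEnd(X)^{\mathrm{op}}\cong\widehat\cohom{}^0(C,\Gamma)=\Gamma_C$. There are nonzero stable maps between any two of the $FP_\lambda$, so they all have the same variety. An $H$-projective module induced from $D_C$ is free over $\Gamma$. Since $e>1$, \eqref{basis} and Lemma~\ref{green} give $X\sim\Ind U$ for a module $U$ with variety $V_C$. By \eqref{enriched}, $\End_{H_C}(U)\sim\Gamma$ is a permutation $kC$-module.

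The Brauer map $\Z(\Gamma)^C\to\Z(\Gamma_C)$ is surjective. So $\Z(\Gamma)^C$ maps onto the center of $\sEnd(\Gamma)$. Now $\Z(\Gamma)^C$ is the endomorphism ring of the graded bimodule $kL$, and $F$ induces an automorphism of its stable quotient. Hence $\Z(\Gamma)^C$ also maps onto the center of $\sEnd(X)=\sEnd(U)$. This action factors through the Brauer map. Comparing dimensions, we see that $\Z(\Gamma_C)\to\Z(\sEnd(U))$ is bijective. Let $z$ be the preimage of the action of $y$, and put $s:=yz^{-1}-1$. Then $z^p=1$, $kL_C=\Gamma_C[s]/(s^p)$, and $s$ is stably zero on $U$.

The stable category of $H_C$-projective $kL_C$-modules is the homotopy category of matrix factorizations of $s^p$ by projective $\Gamma_C[[s]]$-modules. Let $(\mathcal U,d)$ correspond to $U$, and write $d=d_0+sh$ with $d_0$ constant. Then $d_0$ defines a $2$-periodic complex $Y$ of projective $\Gamma_C$-modules. From $d_0^2=0$ we get $dh+hd-sh^2=s^{p-1}$. Let $\theta$ be an exterior variable with contraction $\theta^*$, and let $K$ be the factorization $s\theta^*+s^{p-1}\theta$ over $k[[s]]$, which corresponds to $k$. The cone of $s$ on $\mathcal U$ has differential $d+s\theta^*$, and
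\[(1-h\theta)(d+s\theta^*)(1+h\theta)=d_0+s\theta^*+s^{p-1}\theta.\]
Since $s$ is null-homotopic, $\mathcal U$ is a summand of $Y\otimes K$. The cohomology of $\End(K)$ is an exterior algebra on the odd class $\partial=\theta^*-s^{p-2}\theta$. So for every $2$-periodic complex $Y$ of projectives,
\[\End^0(Y\otimes K)=\End^0(Y)\oplus\End^1(Y)\partial.\]
This ring is local if $Y$ is indecomposable. After replacing $Y$ by a summand we may thus assume $\mathcal U\cong Y\otimes K$.

The class $\partial$ is the derivative of the differential with respect to $s$. It therefore corresponds to the self-extension of $U$ given by deforming $s$ to $s+\epsilon$. For $g\in\End_{L_C}(U)$ we have $g\partial=0$ if and only if $g\in[s,\End_{H_C}(U)]$. In a permutation $kC$-module a fixed point in the image of $y-1$ is a trace. Hence multiplication by $\partial$ is injective on $\sEnd(U)$. It follows that $\End^1(Y)=0$ and $\End^0(Y)^{\mathrm{op}}\cong\Gamma_C$.

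Let $a,b$ be the two differentials of $Y$. As $\End^1(Y)=0$, the orbit of $(a,b)$ is open in the variety of differentials on the underlying modules. So the subgroup of those $t\in k^\times$ with $(ta,b)\cong(a,b)$ is open, and hence equal to $k^\times$. The algebraic group of all these isomorphisms has a cocharacter which maps nontrivially to $k^\times$. Its weight spaces exhibit $Y$ as the folding of a bounded complex $T$. Then $Y\otimes K$ corresponds to $T$ with $s$ acting as zero, so $U\sim T$.

We have obtained a grading $\bigoplus_i\Hom(T,T[2i])$ on $\Gamma_C^{\mathrm{op}}$. By the trace pairing its socle lies in degree $0$. The quiver of $\Gamma_C$ is a cycle, and the socle is spanned by powers of this cycle. So the degrees of the arrows add up to $0$. Even shifts of the summands of $T$ do not change its stable class, and they can be used to make all these degrees $0$. Then $T$ is tilting by (R1).
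\end{proof}

In the faithful case $o(\alpha_\lambda)\ne0$ for $kL$, so $\alpha_\lambda$ does not extend to $L$. We need a substitute.

\begin{Proposition}\label{sphere}
In the faithful case there is for every $\lambda$ a complex of $kL$-modules which is spherical over $H$ and has type $\alpha^C_\lambda$.
\end{Proposition}
\begin{proof}
After tensoring with $S_\lambda$ it suffices to treat $\lambda=0$. Let $n:=(p-1)/e$ and
\[T:=\bigl(P_1\xrightarrow{w}P_0\xrightarrow{\widehat Q}P_0\xrightarrow{v}P_0\to\cdots\xrightarrow{\widehat Q}P_0\xrightarrow{v}P_0\bigr),\]
with $P_0$ in degrees $-2n,\ldots,0$. Each map is the minimal left $\operatorname{add}(P_0)$-approximation of the part to its left. So $T$ is a summand of an iterated mutation of $\Gamma$. Since $\chi(T,T)=2$ and $T$ is indecomposable, $T$ is spherical.

Realize the term of degree $-i$ as $I_{a_i}$, where $a_0=0$ and the successive differences of the $a_i$ are $e,q-1,\ldots,e,q-1,1$. By \eqref{mono} we get $o(T)=-(ne+1)=0$. As $\tr(\epsilon)\ne0$, the map $y^p$ is homotopic to the identity. This gives a homomorphism $kC\to\End(kL\otimes_\Gamma T)$. The complex $kL\otimes_\Gamma T$ has no negative self-extensions. By Keller's theorem \cite{Keller} it therefore lifts to a complex of $(kL,kC)$-bimodules. The derived tensor product with $k$ over $kC$ is a complex $\widetilde T$ of $kL$-modules with $\widetilde T|_H\cong T$.

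We have $\Hom_H(P_0,\widetilde T)\cong k$, concentrated in degree $0$. This yields a map $g\colon P_0\to\widetilde T$ over $L$. We claim that the induced map from $W:=\Hom_H(\widetilde T,S_0)$ to $k$ is a stable isomorphism over $kC$. The counit $P_0\otimes^{\mathbf L}_{\cZ}k\to\widetilde T$ identifies $W$ with the truncation of $\mathbf R\!\Hom_{\cZ}(k,k)$ to cohomological degrees $\le2n$. Write $\Ext_{\cZ}^*(k,k)=k[\xi,\zeta]/(\xi^2)$ with $\xi,\zeta$ of degrees $1,2$, and consider the multiplicative spectral sequence
\[\cohom^*(C,\Ext^*_{\cZ}(k,k))\Longrightarrow\Ext^*_{\cZ\rtimes C}(k,k).\]
Suppose that $d_2\zeta=0$. Then $\zeta$ survives, because the bottom row splits off. The cone of a lift of $\zeta$ shows that $\cone(v\colon\cZ\to\cZ)$ extends to $\cZ\rtimes C$. So $\cone(v\colon P_0\to P_0)$ extends to $L$. But this complex has a local two-dimensional endomorphism ring, and $o=-e\ne0$ by \eqref{mono}. Hence $d_2\zeta=\tau\xi$ with $0\ne\tau\in\cohom^2(C,k)$. Then $d_2(\zeta^j)=j\tau\xi\zeta^{j-1}\ne0$ for $1\le j\le n$. The part of $W$ in cohomological degrees $2j-1$ and $2j$ is thus a shifted cone of $\tau$, which is perfect. This proves the claim.

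We also have $\Hom_H(\widetilde T,S_1)=k[-2n-1]$, and the other simple modules give $0$. Lemma~\ref{top} applied to $\cone(g)[-1]$ shows that $\widetilde T\sim\cone(\widetilde P\to P_0)$, where $\widetilde P$ extends $P_1|_H$. By Lemma~\ref{green}, and by Lemma~\ref{top} for $L_C$, we obtain $\widetilde T\sim\Ind U$ with $U=\cone(h\colon P'\to P_0^C)$. Here $P'$ extends $P_1^C|_{H_C}$ and has variety $V_C$. Finally, $\Hom_{H_C}(P_0^C,U)\sim k$. This complex is the cone of a map from a $kC$-module of dimension $r:=(|Q_C|-1)/e$ to a trivial module of dimension $r+1$. The long exact sequence of Tate cohomology forces this map to be injective. So $h$ maps onto the radical of $P_0^C$, and $U|_{H_C}\cong\alpha_0^C$.
\end{proof}

\subsection{Lifting}
We call $(Q,E,N)$ \emph{exceptional} if $q=p^2$, $e=p-1$, and $N$ has order $p$ and acts faithfully. In this case $P_\lambda^C$ is spherical, but $P_\lambda$ is not. Still, $\sigma_{P_\lambda}$ is a graded stable autoequivalence of $kL$. Indeed, its product with its dual, in either order, is
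\[P_\lambda\otimes P_\lambda^*\to\Gamma\oplus (P_\lambda\otimes\cZ\otimes P_\lambda^*)\to P_\lambda\otimes P_\lambda^*.\]
Here the first map is split injective, the second is split surjective, and $\cZ\sim k^2$ over $kC$.

\begin{Proposition}\label{rankone}
Let $|N|=p$, and let $M$ be a graded stable equivalence from $kL$ to $A$. If $(Q,E,N)$ is not exceptional, then $M$ lifts. Otherwise $M\Theta$ lifts for some product $\Theta$ of the $\sigma_{P_\lambda}$ and their duals.
\end{Proposition}
\begin{proof}
By Proposition~\ref{crossed} we may assume $A=kL$. Let $F$ be an inverse of $M$. We first multiply $F$ on the left by graded derived equivalences so that $F\Gamma$ has type $\Gamma_C$. In the exceptional case we use a shift and a product $\Theta$ instead.

Take $T$ and $z$ from Proposition~\ref{type}. If $C$ acts trivially, then a two-sided tilting complex for $T$, combined with the automorphism $y\mapsto zy$, is a graded derived equivalence which maps $\Gamma$ to $F\Gamma$. We multiply by its inverse. Now consider the faithful case. Let $V$ and $U$ be complexes of $kL_C$-modules with variety in $V_C$ such that $V$ is spherical over $H_C$. If $\widetilde T\sim\Ind V$, then Lemma~\ref{green} gives
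\[\sigma_{\widetilde T}\Ind U\sim\cone\bigl(\Ind V\otimes\Hom_{H_C}(V,U)\to\Ind U\bigr)=\Ind\sigma_VU.\]
Both $\sigma_V$ and its inverse preserve the condition on varieties. By Proposition~\ref{sphere} we can therefore change the type of $F\Gamma$ by any $\sigma_{\alpha_\lambda^C}^{\pm1}$. In the exceptional case we take $\widetilde T=P_\lambda$ and change it by $\sigma_{P^C_\lambda}^{\pm1}$. The Picard group permutes these twists, so by (R4) we reach type $\Gamma_C$ after a shift.

It remains to show that $F$ is now stably a shifted Morita equivalence. Let $Y_\lambda$ be a module representing $F^{-1}S_\lambda$. Then $Y_\lambda|_C\sim\Hom_H(F\Gamma,S_\lambda)\sim k$. So $Y_\lambda^*\otimes Y_\lambda=k\oplus Y'$ with $Y'$ projective over $C$. By (R1), $Y'$ is also projective over $H$. Since $Y_\lambda$ and $S_\lambda$ have the same stable self-extensions, $\widehat\cohom{}^*(L,Y')=0$. By Lemma~\ref{green}, $Y'$ is stably induced from the $p$-group $D_C$. Hence $Y'$ is projective, and $Y_\lambda$ is endotrivial. As $D\unlhd L$, (R5) shows that $Y_\lambda[-j_\lambda]$ is stably simple for some $j_\lambda\in\ZZ$.

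Put $d:=|Q:Q_C|\in\{1,p\}$. Suppose that a class in $\widehat\cohom{}^i(D,k)$ restricts to a stable isomorphism on $Q$. Then $i$ is even. Moreover $i\ge0$, because restriction from $Q_0\times C$ to $Q_0$ vanishes in negative degrees. Finally $2d\mid i$, because for $d=p$ the $D$-invariants in $\cohom^*(Q_0\times C,k)$ modulo nilpotents lie in $k[t_0^p-t_0t_C^{p-1},t_C]$. Here $t_0$ and $t_C$ are the degree $2$ generators for $Q_0$ and $C$.

Conversely, such a class exists for $i=2d$; for $d=p$ take the Evens norm from $Q$. Since $d\equiv1\pmod e$, it gives maps $S_\lambda\to S_{\lambda+1}[2d]$ which are stable isomorphisms over $H$ but not over $L$. Their images under $F^{-1}$ are classes of degree $2d+j_{\lambda+1}-j_\lambda$ between simple modules, with the same two properties. These degrees are therefore positive multiples of $2d$. Summing over $\lambda$ shows that all $j_\lambda$ are equal. Now (R3) applies.
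\end{proof}

\section{Arbitrary grading groups}
The deformation argument below is a special case of Rouquier's theorem that the identity component of the outer automorphism group is a stable invariant \cite{RouquierAut}.

\begin{Theorem}\label{lift}
Let $N$ be a $p$-group acting on $Q$ such that $(Q,E,N)$ is not exceptional. Then every graded stable equivalence $M$ from $kL$ to a crossed product $A$ lifts.
\end{Theorem}
\begin{proof}
By (R1) we may assume $N\ne1$. Choose $C=\langle c\rangle\le\Z(N)$ of order $p$, with $C\le\C_N(Q)$ if $\C_N(Q)\ne1$. Then $(Q,E,C)$ is not exceptional. By Proposition~\ref{rankone} and Lemma~\ref{reduce} we may assume that $\Lambda\cong\Gamma$ and that $M$ is a bimodule such that $M|_C$ is stably a Morita equivalence. Let $S$ be a simple $A$-module; it has dimension $1$. Let $Y$ be a $kL$-module with $MY\sim S$. Then $Y|_{QC}\sim k$. It suffices to prove that $Y|_D$ is endotrivial. For then $Y|_D\sim k$ by (R5), so $Y$ is stably simple and (R3) applies.

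Endotriviality can be checked on elementary abelian subgroups. Each of them lies in $Q_0\times N'$ for an elementary abelian subgroup $N'$ with $C\le N'\le N$. After restricting we may assume that $N=C\times\langle y_1\rangle\times\cdots\times\langle y_r\rangle$ is elementary abelian with $r\ge1$. Then $C$ is central in $L$. Put $s:=c-1$, let $Q_0=\langle x_0\rangle$, and consider
\[0\ne a=a'(x_0-1)+a''s+\sum a_i(y_i-1)\qquad(a',a'',a_i\in k).\]
By \cite[Theorem~5.6]{CFP} it is enough to show that every such $a$ has one Jordan block of size $1$ on $Y$, with all other blocks of size $p$. This is known if all $a_i$ vanish, so let $a_j\ne0$.

For $b\in k$ let $\theta_b$ be the automorphism of $kL$ which maps $y_j$ to $y_j(1+bs)$ and fixes $H$, $c$ and the other $y_i$. The modules $M({}_{\theta_b}Y)$ form an algebraic family with constant restriction to $\Lambda$. For $b=0$ we get the sum of $S$ and a projective module. Having a given projective summand is an open condition. So for almost all $b$ we get the same projective summand with a one-dimensional complement, which must be $S$. Hence ${}_{\theta_b}Y\sim Y$ for almost all $b$.

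For these $b\ne0$, the element $a$ has the same Jordan type on $Y$ as $b^{-1}\theta_b(a)=b^{-1}a+a_jy_js$. The element $y_js$ has the same Jordan type as $s$, which is the required one. This type means that the $(p-1)$-th power has the largest possible rank, which is an open condition. So $b^{-1}a+a_jy_js$ has this type for almost all $b$.
\end{proof}

\section{Rouquier's Conjecture}
Let $B$ be a block of $\cO G$ with defect group $D$, inertial quotient $E$ and cyclic hyperfocal subgroup $Q\ne1$. By \cite{Watanabe}, the fusion system of $B$ is that of $L:=D\rtimes E$. Hence $Q=[D,E]$, the group $E\ne1$ acts faithfully on $Q$, the prime $p$ is odd, and $D=Q\rtimes R$ with $R:=\C_D(E)$. Thus $L=H\rtimes R$ is as in Section~2. Every subgroup of $D$ is fully normalized. Let $\cN$ be the set of subgroups of $D$ which are not conjugate into $R$. It contains all $U\ge Q_0$, and $\C_L(U)=\C_D(U)$ for $U\in\cN$. If $U\in\cN$ and $U\cap Q=1$, then also $\N_L(U)=\N_D(U)$.

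We use the standard theory of source algebras and of the Brauer construction as in \cite{LinckelmannBook}. Let $A=ikGi$ be a source algebra of $k\otimes B$. For a bimodule $X$ we write $X(U)$ for the Brauer construction at the diagonal subgroup $\Delta U$. The algebra $A(U)$ is Morita equivalent to the corresponding block of $k\C_G(U)$, and it is separable over $k\C_D(U)$.

\subsection{The hyperfocal subalgebra}
By Puig's theorem \cite[Theorem~1.8]{PuigHyp} there is a $D$-stable subalgebra $\Lambda$ containing $Q$ such that $A=\bigoplus_{r\in R}\Lambda r$. So $A$ is graded by $R=D/Q$. We need the following properties; related statements appear in \cite{PuigHyp,HZZ}.

\begin{Lemma}\label{hyp}
Let $U\le D$.
\begin{enumerate}[(i)]
\item Every $g\in E$ is induced on $D$ by a unit of $\Lambda$.
\item $A$ has a symmetrizing form supported on $\Lambda$, and it induces a symmetrizing form on $\Lambda(U)$.
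\item $\Lambda(U)$ is indecomposable, and $A(U)=\Lambda(U)\C_D(U)$.
\end{enumerate}
\end{Lemma}
\begin{proof}
(i) Some unit $a\in A$ induces $g$. The Brauer quotient of $A$ at the $g$-twisted diagonal is free on $a$ over the local ring $A(D)=k\Z(D)$, and it is graded by $\Z(R)$. So it is generated by a homogeneous component $a_r$ of $a$ with $r\in\Z(R)$. Since $A^D$ is local, $a_r$ is a unit inducing $g$. Now $a_r^e$ is a unit of $A^D$, so $r^e\in\Z(D)Q$. Hence $r\in\Z(D)Q$, and we multiply $a_r$ by a suitable element of $\Z(D)$.

(ii) Let $t$ be the standard form on $A$, and let $t'$ be its composition with the projection onto $\Lambda$. Then $t'$ is symmetric, so $t'=t(z\,\cdot)$ for some $z\in\Z(A)$. For $1\ne u\in D$ we have $t(ui)=0$. Indeed, after lifting to $\cO$, the number $|G|t(ui)$ is the trace of $u$ on the free right $\cO D$-module $\cO Gi$. So $t$ and $t'$ agree on the socle $k\widehat{\Z(D)}$ of $A(D)$, where $t$ is nonzero. Hence $z$ is not nilpotent, and so it is a unit. Since $t$ is nondegenerate on $A(U)$, so is $t'$.

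(iii) The identity is primitive in $\Lambda^D$, and $\Lambda(D)\ne0$. The uniqueness of subpairs in a $p$-permutation algebra \cite[Theorem~1.8]{BP} shows that $\Lambda(U)$ has only one block. The algebra $A(U)$ is graded by $\C_R(UQ/Q)$, with identity component $\Lambda(U)$. Suppose that its support generates a group $R'$ which is larger than the image of $\C_D(U)$. Choose $0\ne\pi\in\Hom(R',\FF_p)$ vanishing on that image. Then $\delta(a):=\pi(\deg a)a$ is a nonzero derivation which kills $k\C_D(U)$. By separability it is inner. As $\delta$ is diagonalizable, it is induced by a semisimple element, whose spectral idempotents are central in $\ker\delta$.

Derivations kill central idempotents. Using this repeatedly, we see that the central idempotents of an algebra graded by a $p$-group lie in its identity component. So our spectral idempotents are central in $\Lambda(U)$. This gives $\delta=0$, a contradiction.
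\end{proof}

For $U\in\cN$ the relevant block of $\N_D(U)\C_G(U)$ is nilpotent with defect group $\N_D(U)$. So \cite{PuigNil} gives an isomorphism of interior algebras
\begin{equation}\label{nil}
A(U)\otimes_{k\C_D(U)}k\N_D(U)\cong\End_k(W_U)\otimes k\N_D(U),
\end{equation}
where $W_U$ is an endopermutation module for $\N_D(U)/U$ with a summand of full vertex. Let $\delta_U$ be its class in the Dade group. These classes are compatible with $L$-conjugation. Taking Brauer quotients in \eqref{nil} shows that they are also compatible with deflation and restriction.

\begin{Lemma}\label{dade}
There are an $E$-stable complex $\cV$ of permutation $kD$-modules and an $L$-invariant integer-valued function $f$ such that, for every $U\le D$, the complex $\cV(U)$ is quasi-isomorphic to $V_U[f(U)]$ for an endopermutation module $V_U$. For $U\in\cN$ the class of $V_U$ is $\delta_U$.
\end{Lemma}
\begin{proof}
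We extend the family $(\delta_U)$ to the subgroups $S\le R$ and their conjugates by descending induction. Let $P:=\N_D(S)/S=\C_Q(S)\rtimes\N_R(S)/S$. The classes already defined give a compatible family for the nontrivial subgroups of $P$. Bouc's theorem \cite{BoucGlue} states that for odd $p$ such a family comes from a Dade class of $P$, unique modulo $T(P)$, provided $\cohom^1(\mathcal A_{\ge2}(P),\ZZ)=0$. Here the poset is empty or contractible. If $P$ is cyclic, then $E$ acts trivially on its Dade group. Otherwise the solutions form a torsor under $T(P)=\ZZ$, and $\Hom(E,\ZZ)=0$. So there is an $E$-stable solution $\delta_S$, which we transport to the conjugates of $S$.

We arrive at an $E$-stable class $\delta_1$ of $D$. For $V\le D$ let $\omega_V$ be the characteristic function of the set of subgroups conjugate into $V$. These functions form a basis of the integral superclass functions of $D$. Mapping $\omega_V$ to the relative syzygy $\Omega_{D/V}$ defines an epimorphism onto the Dade group \cite{BoucDade}. Its kernel is the group of dimension functions of virtual real representations \cite{BY}. This is a permutation $\ZZ E$-module, with basis indexed by the irreducible rational representations, so its first cohomology vanishes. Hence $\delta_1$ has an $E$-stable preimage $f=\sum n_V\omega_V$. Now take
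\[\cV:=\bigotimes_V\bigl(k[D/V\sqcup D/V]\to k\bigr)^{\otimes n_V},\]
with $k$ in degree $0$ and with duals for negative exponents.
\end{proof}

Such complexes are Rickard's endosplit resolutions \cite{Rickard96}. A general result on their stability under fusion is due to Huang \cite{Huang}.

\subsection{Gluing}
A \emph{precomplex} is a bounded sequence of modules and maps $d$, where we do not require $d^2=0$. A \emph{family} is a set of subgroups closed under conjugation and under taking subgroups. The following lemma is a variant of an argument of Bouc and Rouquier (compare \cite[Theorem~5.6]{Rouquier}).

\begin{Lemma}\label{bouc}
Let $\cX$ be a family of $p$-subgroups of a finite group, and let $X$ be a precomplex of $p$-permutation modules. Suppose that for every $p$-subgroup $V\notin\cX$ the Brauer construction $X(V)$ is a complex with cohomology only in degree $0$. Then modulo maps which factor through relatively $\cX$-projective $p$-permutation modules, $X$ is a complex homotopy equivalent to a module in degree $0$. If these $X(V)$ are acyclic, then $X$ is contractible in the same sense.
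\end{Lemma}
\begin{proof}
Considering orbit sums shows that a map vanishes in the quotient category if and only if its Brauer constructions outside $\cX$ vanish. So $X$ is a complex there, and we remove its contractible summands. Suppose that the last nonzero term $X^n$ has $n>0$. Choose a maximal vertex $V\notin\cX$ among its summands. Then $X^{n-1}(V)\to X^n(V)$ is an epimorphism onto a nonzero projective module for the normalizer of $V$ modulo $V$. So it splits. Hence a component of $X^{n-1}\to X^n$ is an isomorphism between summands with vertex $V$, which is a contradiction. The dual argument applies in negative degrees. In the acyclic case the argument also applies for $n=0$.
\end{proof}

We say that two precomplexes \emph{agree modulo projectives} if their images in the stable module category are isomorphic as sequences.

\begin{Lemma}\label{rectify}
Let $Y$ be a precomplex over a self-injective algebra such that $d^2$ is stably zero. Suppose that the complex $\underline{\Hom}^\bullet(Y,\Omega^jY)$ of termwise stable homomorphisms is exact in degree $j+2$ for all $j\ge1$. Then $Y$ agrees modulo projectives with a bounded complex.
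\end{Lemma}
\begin{proof}
Choose complete resolutions $(T^{n,\bullet},d_0)$ with $Y^n=\ker(T^{n,0}\to T^{n,1})$. Lift $d$ to a map $d_1$ which anticommutes with $d_0$. We construct maps $d_j\colon T^{n,i}\to T^{n+j,i+1-j}$ such that $(\sum d_j)^2=0$. The map $d_2$ exists because $d^2$ is stably zero. Suppose that $d_0,\ldots,d_j$ are given with $j\ge2$, and that the equations hold up to this order. Then $\sum_{a=1}^jd_ad_{j+1-a}$ defines a cocycle in $\underline{\Hom}^{j+1}(Y,\Omega^{j-1}Y)$. By hypothesis it is a coboundary. So after changing $d_j$ by a $d_0$-cycle it is null-homotopic, and this gives $d_{j+1}$.

The sum of all $Y^n$ and all $T^{n,i}$ with $i<0$ is stable under $\sum d_j$. We delete its terms in sufficiently low total degrees.
\end{proof}

Call a graded $(A,kL)$-bimodule \emph{splendid} if it is a graded summand of a sum of bimodules $A\otimes_{kV}kL$ with $V\le D$. Since the fusion systems agree, the Brauer construction commutes with duals of these bimodules and with their tensor products over $A$ and $kL$ \cite[Chapter~9]{LinckelmannBook}. By Lemma~\ref{hyp}(i), each $l\in L$ is induced on $D$ by a unit $a_l\in A$ of the same degree. We have
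\begin{equation}\label{brauer}
(A\otimes_{kV}kL)(U)=\bigoplus_{Vl,\ lUl^{-1}\le V}a_lA(U)a_l^{-1}\,a_l^{-1}\otimes l,
\end{equation}
where the summand for $Vl$ means the Brauer quotient of $A\otimes l$; the map $a\mapsto aa_l^{-1}\otimes l$ identifies it with $A(U)$ and preserves degrees. So by Lemma~\ref{hyp}(iii), the Brauer construction $X(U)$ of a splendid bimodule is graded by $\C_D(U)/\C_Q(U)$.

Let $\cX$ be an $L$-stable family of subgroups of $D$. An \emph{equivalence outside $\cX$} is a precomplex $X$ of splendid bimodules and graded maps with the following property: for all $U\notin\cX$, the sequence $X(U)$ is a complex inducing a derived equivalence between $k\C_L(U)$ and $A(U)$.

For $U\cap Q=1$ put
\[A_U:=\Lambda(U)\otimes_{k\C_Q(U)}k[\N_D(U)/U],\qquad B_U:=k[\N_L(U)/U].\]
By Lemma~\ref{hyp} these are symmetric crossed products for the group $\N_D(U)/U\C_Q(U)$. The terms of $X(U)_1$ are modules over their diagonal algebra $\Delta_U$.

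\begin{Proposition}\label{glue}
Let $X$ be an equivalence outside $\cX$, and let $U$ be maximal in $\cX$ with $U\cap Q=1$.
\begin{enumerate}[(i)]
\item There is a graded stable equivalence $M$ from $B_U$ to $A_U$ such that $M_1$ agrees with $X(U)_1$ modulo projectives.
\item Suppose that some such $M$ lifts to $M'$. Let $\cX'$ be obtained from $\cX$ by removing the conjugates of $U$. Then there is an equivalence $X'$ outside $\cX'$ such that $X'(U)_1$ is quasi-isomorphic to $M'_1$ and $X'(V)=X(V)$ for $V\notin\cX$.
\end{enumerate}
\end{Proposition}
\begin{proof}
(i) Consider the cones of the unit $kL\to X^*\otimes_AX$ and the counit $X\otimes_{kL}X^*\to A$. Their terms correspond to $p$-permutation bimodules whose vertices are diagonals twisted by fusion. Their Brauer constructions outside $\cX$ are acyclic. By Lemma~\ref{bouc} they are contractible modulo bimodules with vertices coming from $\cX$. Since $U$ is maximal, the Brauer construction at $U$ turns such bimodules into projective ones. Thus, modulo projectives, $Y:=X(U)_1$ is a complex, and $Y^*$ is a tensor inverse of $Y$ up to homotopy.

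By adjunction, $\underline{\Hom}^\bullet(Y,\Omega^jY)$ arises from the product of $Y^*$ and $Y$ by applying the additive functor $\underline{\Hom}((B_U)_1,\Omega^j(-))$. So it is exact outside degree $0$. Lemma~\ref{rectify} gives a complex $M_1$ which agrees with $Y$ modulo projectives. The cones of its unit and counit are contractible modulo projectives, and hence perfect.

(ii) A stable isomorphism is a roof of two maps with perfect cones. So by forming two cones with bounded complexes of projectives, we find a complex $Y'$ which is quasi-isomorphic to $M'_1$ and still agrees with $Y$ modulo projectives. After adding contractible complexes of projectives, we may assume $(Y')^n=Y^n\oplus\Pi^n$ with $\Pi^n$ projective. The differential of $Y'$ is that of $Y$ plus a map $h$ which factors through projectives.

By \eqref{brauer}, $(A\otimes_{kU}kL)(U)_1$ is the free $\Delta_U$-module of rank $1$. Graded maps from $A\otimes_{kU}kL$ to a splendid bimodule $Z$ correspond to elements of $Z_1^{\Delta U}$, and these map onto $Z(U)_1$. The dual statement holds for maps into $A\otimes_{kU}kL$. Lifting idempotents, we see that $\Pi^n$ lifts to a splendid bimodule $\widetilde\Pi^n$ which is relatively $\Delta U$-projective. Moreover, $h$ lifts to a graded map $\widetilde h$ which factors through such bimodules. Put $X':=X\oplus\widetilde\Pi$ with the map $d+\widetilde h$. The Brauer constructions outside $\cX$ are unchanged, and $X'(U)_1=Y'$.
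\end{proof}

\subsection{The equivalence}
\begin{Theorem}\label{main}
Let $B$ be a block of $\cO G$ with defect group $D$, inertial quotient $E$ and nontrivial cyclic hyperfocal subgroup $Q$. Then $B$ is splendidly Rickard equivalent to $\cO[D\rtimes E]$, and to its Brauer correspondents in $\N_G(D)$ and $\N_G(Q)$. In particular Rouquier's Conjecture holds for $B$.
\end{Theorem}
\begin{proof}
We construct equivalences outside smaller and smaller families. For the subgroups $U\in\cN$ already treated, we maintain that $X(U)$ has cohomology only in degree $-f(U)$, with $f$ as in Lemma~\ref{dade}.

\emph{Step 1: subgroups containing $Q_0$.} Regard $A\otimes\cV$ as a complex of graded $(A,kD)$-bimodules via $(a\otimes m)u=au\otimes u^{-1}m$. Its Brauer construction at $U$ is $A(U)\otimes\cV(U)$. By Lemma~\ref{bouc}, $\cV^*\otimes\cV$ is homotopy equivalent to $\End_k(V_1)$. So the opposite endomorphism ring of $A\otimes\cV$ in the homotopy category is $\cE^D$, where $\cE:=A\otimes\End_k(V_1^*)$. The graded endomorphisms form $\cE_1^D$.

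Up to conjugation there is a unique primitive idempotent $j\in\cE_1^D$ with $\Br_D(j)\ne0$. By Green's theorem it is primitive in $\cE^D$. Let $X_0$ be the corresponding summand of $A\otimes\cV$. Since $Q_0\le\Z(D)$, \eqref{nil} gives
\[\cE(Q_0)\cong\End_k(W_{Q_0}\otimes V_{Q_0}^*)\otimes kD.\]
Here $W_{Q_0}\otimes V_{Q_0}^*$ is a permutation module with a trivial summand, and $\Br_{Q_0}(j)$ is primitive in $\cE(Q_0)^D$. Hence $(j\cE j)(Q_0)\cong kD$, and $(j\cE j)(U)\cong k\C_D(U)$ for $U\ge Q_0$. So the cohomology of $X_0(U)$ is a projective $A(U)$-module in degree $-f(U)$, with opposite endomorphism ring $k\C_D(U)$. As $A(U)$ has only one simple module, this is a Morita equivalence.

By Lemmas~\ref{hyp}(i) and \ref{dade}, twisting the right action by an element of $E$ preserves $A\otimes\cV$ up to graded isomorphism. By uniqueness it preserves $X_0$. The graded endomorphism ring of $X_0\otimes_{kD}kL$ in the homotopy category is thus a crossed product of a local algebra with the cyclic $p'$-group $E$. A primitive idempotent gives a summand $X$ whose restriction is homotopy equivalent to $X_0$. This $X$ is an equivalence outside $\{U:U\cap Q=1\}$.

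\emph{Step 2: the other subgroups in $\cN$.} We treat these in descending order. Let $U$ be the next one, put $P:=\N_D(U)/U$, and take $M$ from Proposition~\ref{glue}(i). Then $B_U=kP$, and $A_U\cong\End_k(W_U)\otimes kP$ by \eqref{nil}. So $M=W_U\otimes J$ for a stable autoequivalence $J$ of $kP$.

Consider the complex $\cV(U)^*\otimes M$ of permutation $k[P\times P]$-modules, with diagonal left action. At a nontrivial subgroup, its Brauer construction vanishes unless that subgroup is a twisted diagonal with first projection $U'/U\ne1$. In that case the two factors have cohomology only in degrees $f(U')$ and $-f(U')$. By Lemma~\ref{bouc} the complex is stably a permutation module. It is quasi-isomorphic to $V_U^*\otimes W_U\otimes J[-f(U)]$, and $k$ is a summand of $V_U^*\otimes W_U$. Hence $J[-f(U)]$ is stably a permutation bimodule. Being a stable equivalence, it is stably a transitive one whose vertex has order $|P|$. This is a Morita equivalence. So $M$ lifts to a complex with cohomology only in degree $-f(U)$, and Proposition~\ref{glue}(ii) applies.

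\emph{Step 3: subgroups of $R$.} For $S\le R$ the algebra $B_S$ is the group algebra attached in Section~2 to the triple $(\C_Q(S),E,\N_R(S)/S)$. If this triple is not exceptional, then Theorem~\ref{lift} and Proposition~\ref{glue} allow us to remove $S$ from the family as soon as it is maximal.

Suppose that the triple is exceptional. Then $\C_R(Q)\le S$, since otherwise $\N_{S\C_R(Q)}(S)/S$ would be a nontrivial group acting trivially on $\C_Q(S)$. As $R/\C_R(Q)$ is cyclic, $S$ is the unique subgroup of index $p$ in $R$ which contains $\C_R(Q)$. We treat this $S$ immediately after $R$. Take $M$ from Proposition~\ref{glue}(i). By Proposition~\ref{rankone}, $M\Theta$ lifts for a product $\Theta$ of twists along the modules $P_\lambda$ of $B_S$ and their duals.

Let $\widetilde\Theta$ be the same product formed with the modules $P_\lambda$ of $kL$. Its factors are the complexes
\[kL\varepsilon_\lambda\otimes_{kR}\varepsilon_\lambda kL\to kL\]
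and their duals, where the $\varepsilon_\lambda$ are the primitive idempotents of $kE$. The Brauer construction of $\widetilde\Theta$ is the identity at $U\in\cN$. At $R$ it is a derived equivalence by (R4), because $|\C_Q(R)|=p=e+1$. At $S$ it gives $\Theta$. So $X\otimes_{kL}\widetilde\Theta$ is an equivalence outside the same family as $X$, and Proposition~\ref{glue}(ii) applies to it with $M\Theta$. Afterwards we treat the remaining subgroups of $R$ in descending order.

\emph{Step 4: conclusion.} We have found an equivalence $X$ outside the empty family. In particular $X=X(1)$ is a complex. By Lemma~\ref{bouc} the cones of its unit and counit are contractible. So $kGi\otimes_AX$ is a splendid Rickard complex. It lifts to $\cO$ by \cite[Theorem~5.2]{Rickard96}. The two Brauer correspondents have the same defect group and fusion system as $B$. Hence they are splendidly Rickard equivalent to $\cO L$ as well.
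\end{proof}

From now on we assume that the field of fractions of $\cO$ is large enough. Splendid equivalences induce isotypies \cite{Rickard96,LinckelmannBook}, and perfect isometries preserve heights \cite{Broue}. This gives the following.

\begin{Corollary}\label{heights}
Let $B$ be a block of a finite group with a nontrivial cyclic hyperfocal subgroup. Then $B$ is isotypic to its Brauer correspondent in $\N_G(D)$, and $k_i(B)=k_i(D\rtimes E)$ for all $i\ge0$. In particular $B$ satisfies the Alperin-McKay Conjecture.
\end{Corollary}

\section{Metacyclic defect groups}
We return to the blocks considered in \cite{Sambale}. The numerical part of the next theorem also follows from the isotypies mentioned in the introduction.

\begin{Theorem}\label{meta}
Let $p$ be odd, and let $B$ be a $p$-block with a nonabelian metacyclic defect group $D$ and inertial quotient $E$ of order $e$. Then $B$ is splendidly Rickard equivalent to $\cO[D\rtimes E]$ and to its Brauer correspondent in $\N_G(D)$. If
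\[D=\langle x,y\mid x^{p^m}=y^{p^n}=1,\ yxy^{-1}=x^{1+p^l}\rangle\]
with $0<l<m$ and $m-l\le n$, then $l(B)=e$ and
\begin{align*}
k_0(B)&=\Bigl(\frac{p^l-1}{e}+e\Bigr)p^n,&k_i(B)&=\frac{p-1}{e}\,p^{n+l-i-1}\quad(1\le i\le m-l),&k_i(B)&=0\quad(i>m-l).
\end{align*}
\end{Theorem}
\begin{proof}
If $B$ is nilpotent, the equivalence follows from \cite{PuigNil,Rickard96}, since for odd $p$ every indecomposable endopermutation module over $k$ has an endosplit resolution by \cite{BoucDade}. Otherwise $D$ has the given presentation, the fusion system is controlled, and we may assume that $E$ acts faithfully on $\langle x\rangle$ and fixes $y$ (see Section~2 of \cite{Sambale}). Then $Q=\langle x\rangle$, and Theorem~\ref{main} applies.

It remains to count the characters of $\langle x\rangle\rtimes(E\times\langle y\rangle)$. There are $ep^n$ characters over the trivial character of $\langle x\rangle$. The other characters of $\langle x\rangle$ fixed by $y$ form $(p^l-1)/e$ orbits, and each orbit yields $p^n$ characters of degree $e$. For $1\le i\le m-l$, the characters of order $p^{l+i}$ form $(p-1)p^{l-1}/e$ orbits of length $ep^i$. Each of these yields $p^{n-i}$ characters of degree $ep^i$.
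\end{proof}

Since $k_1(B)>0$, this contains the Height Zero Conjecture for these blocks. The prime $2$ has to be excluded in Theorem~\ref{meta}. For example, the principal $2$-block of $S_4$ has two simple modules, while its Brauer correspondent has only one.

\end{document}
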